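# Measurements can only gauge Abelian symmetries: the hierarchy of string-net phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** A *shot* is a constant-depth local circuit, followed by single-site measurements and a constant-depth correction that may depend arbitrarily on all outcomes. We prove a structure theorem for every shot that converts one string-net phase into another. It follows that the phases reachable from a product state through a chain of string-net phases are exactly the solvable ones, which excludes Fibonacci and non-solvable quantum doubles. We also determine exactly which string-net phases can be prepared in one shot, and show that the hierarchy by number of shots is strict at every level.

## 1. Introduction

### Previous results

Bachmann, Rahnama and Tournaire [1] prove that measuring a symmetry-protected spin chain creates long-range order. The question behind their work is how phases are classified once local measurements are allowed. In two dimensions, the best known constructions from a product state are these:

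- One shot prepares any theory with a Lagrangian subgroup, that is, a group of Abelian bosons equal to its own centralizer [2].
- Finitely many shots prepare the quantum double $D(G)$ of a solvable group [3,4]. The derived length of $G$ suffices [3].
- Finitely many shots prepare every solvable string-net phase [5].
- Logarithmically many shots prepare every string-net phase [6].

Tantivasadakarn, Vishwanath and Verresen [3] proposed a hierarchy of phases by number of shots. They argued on physical grounds that Fibonacci and non-solvable doubles cannot be reached at all. Ren, Tantivasadakarn and Williamson [5] conjectured that only solvable theories can be reached.

The known rigorous obstructions concern other operations: unitary circuits [7], local channels without classical communication [8], and Clifford circuits combined with shallow circuits [9]. To my knowledge, no string-net phase had been proved to need even two shots.

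### Results

We work with qudits on the square lattice and write $\Lambda_L=[-L,L]^2\cap\mathbb Z^2$. A *model* is a Levin–Wen model with a fixed number of product ancillas per site. Its anyon theory is a unitary modular category. The product state has theory $\mathrm{Vec}$.

A *shot of depth $r$* has three steps:

1. Apply a nearest-neighbour circuit of depth $r$.
2. Measure a designated qudit at every site in a fixed basis.
3. Apply to the remaining qudits a nearest-neighbour circuit of depth $r$, chosen as an arbitrary function of all outcomes.

The gates are arbitrary. No symmetry or translation invariance is assumed.

**Definition.** Write $\mathcal A\to\mathcal B$ if there are models with theories $\mathcal A,\mathcal B$ and a depth $r$ with the following property. For every $L$ and $\epsilon>0$, there is a depth-$r$ shot on some finite lattice containing $\Lambda_L$ whose input and outcome-averaged output are $\epsilon$-close on $\Lambda_L$ to the two ground states. We say $\mathcal B$ is *reachable from $\mathcal A$ in $k$ shots* if $\mathcal A=\mathcal B_0\to\dots\to\mathcal B_k=\mathcal B$.

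This covers exact protocols with any boundary conditions. It also covers protocols whose output merely has vanishing energy density, by restricting to a typical square.

For a unitary braided fusion category $\mathcal C$, let $\overline{\mathcal C}$ be the result of condensing all transparent bosons. Formally, it is the de-equivariantization by the maximal Tannakian subcategory of the Müger centre. Let $\mathcal C_{\rm ad}$ be the subcategory generated by the objects $c\otimes\bar c$ with $c$ simple, and put
$$\mathcal C^\flat=\overline{\mathcal C_{\rm ad}}.$$
Write $\langle\mathsf L\rangle_X$ for the Reshetikhin–Turaev invariant of a framed oriented link $\mathsf L$ with all components coloured by $X$.

**Theorem 1.** *Suppose $\mathcal A\to\mathcal B$, and let $B=\bigoplus_{b\in\operatorname{Irr}\mathcal B}b\otimes\bar b$. There is an object $F\in\mathcal A$ with $\langle\mathsf L\rangle_F=\langle\mathsf L\rangle_B$ for every $\mathsf L$. Consequently $\mathcal B^\flat\simeq\overline{\mathcal D}$ as braided categories, for some fusion subcategory $\mathcal D\subset\mathcal A$.*

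The category $\overline{\mathcal D}$ comes from $\mathcal A$ by discarding anyons and condensing bosons. The theory $\mathcal B$ is recovered from $\mathcal B^\flat$ by an equivariantization and an extension, both by Abelian groups. This is the meaning of the title.

**Theorem 2.** *For string-net theories the following hold.*

*(a) $\mathcal B$ is reachable from $\mathrm{Vec}$ if and only if it is solvable in the sense of [16]. In particular, doubled Fibonacci and $D(G)$ with $G$ non-solvable are not reachable.*

*(b) $\mathrm{Vec}\to\mathcal B$ if and only if $\mathcal B$ has a Lagrangian subgroup. For $D(G)$ this holds exactly when $G$ is nilpotent of class at most two. Both $D(S_3)$ and doubled Ising need exactly two shots.*

*(c) Reaching $D(G)$ from $\mathrm{Vec}$ takes at least as many shots as the Fitting length of $G$. For every $k$, some $D(G)$ needs exactly $k$ shots.*

*(d) Two theories without nontrivial Abelian anyons are reachable from each other only if they are equivalent.*

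The constructions are those of [2,3,5]. All the lower bounds are new.

**Scope.** Reachability requires each shot to end in a string-net phase, as the protocols of [3,5] do. So Theorem 2 proves the conjectures of [3,5] for transitions between such phases. I do not treat multi-shot protocols with arbitrary intermediate states, such as critical ones. The one-shot statements involve no intermediate state.

### Idea of the proof

The string operators of the output depend on all measurement outcomes, so they are not local operators for the input. Two facts overcome this. First, a band carrying $b\otimes\bar b$ is determined, including its phase, by local reduced states and a choice at each end (§4). Second, the area law lets us estimate those reduced states without touching any given rectangle or half-plane that avoids the band (§5). Hence bands in the output are anyon pairs of the input (§6), with the same link invariants (§7).

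## 2. Facts about string-net models

Write $X^{+r}$ for the $r$-neighbourhood of $X$ in the sup metric, and $\|\cdot\|_X$ for the trace norm on $X$. A model has commuting projectors $Q_z$ supported in $z^{+r_0}$, for a constant $r_0$. On $\mathbb Z^2$ it has a unique frustration-free ground state $\omega$, with GNS vector $\Omega$. A state is *clean on $N$* if $Q_z=1$ for all $z\in N$. Put $P_N=\prod_{z\in N}Q_z$.

A *hole* is a square $x^{+\rho}$ with $\rho\ge r_0$. A *string* $\sigma$ is a simple axis-parallel path from the centre of a source hole $X$ to the centre of a target hole $Y$, meeting both holes horizontally. Distinct features are always well separated on the scale $r_0$.

Each hole has a nonzero finite-dimensional internal space $\mathcal H_X^a$ for each anyon $a$. This space also depends on the hole's role and the side where the string attaches. We view $M\in\bigoplus_a\mathcal H^a_X\otimes\mathcal H^a_Y$ as a block matrix $(M^a)$ with rows indexed by the source.

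We use only the following standard properties.

**(M1) Area law.** The entropy of $\omega$ on a rectangle is at most a constant times its perimeter.

**(M2) Local topological order.** If $N$ is a topological disc and $X^{+r_0}\subset N$, then $P_NOP_N=\omega(O)P_N$ for every $O$ supported in $X$.

**(M3) Pair creation.** There are operators $W_\sigma(M)$, linear in $M$ and supported in $(X\cup\sigma\cup Y)^{+r_0}$, with $\|W_\sigma(M)\|=\|W_\sigma(M)\Omega\|$. The vectors $W_\sigma(M)\Omega$ are exactly the vectors that are clean outside $X\cup Y$.

**(M4) Overlaps.** Take two systems of disjoint strings with the same sources, targets and attachment sides. Thicken the strings to horizontal ribbons. Place the primed system above the other with reversed orientation, and join the two vertically at the holes. This gives a framed link $\mathsf L$, and
$$\Big\langle\prod_i W_{\sigma_i'}(M'_i)\Omega,\ \prod_i W_{\sigma_i}(M_i)\Omega\Big\rangle=\sum_{\vec a}\langle\mathsf L\rangle_{\vec a}\prod_{\text{components}}\operatorname{Tr}\big(M^a_{i_1}M'^{a*}_{j_1}M^a_{i_2}M'^{a*}_{j_2}\cdots\big).$$
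The sum is over simple colourings, and each trace follows one component with its colour $a$. In particular $\|W_\sigma(M)\Omega\|^2=\sum_ad_a\operatorname{Tr}M^aM^{a*}$, where $d_a$ is the quantum dimension. Also $W_\sigma(M)\Omega$ is unchanged by isotopies of $\sigma$ that fix its end segments.

**(M5) Local states.** There is a $*$-homomorphism $\pi_X$ from $\bigoplus_a\operatorname{End}\mathcal H^a_X$ to the operators on $X^{+r_0}$, with $\pi_X(A)W_\sigma(M)\Omega=W_\sigma(AM)\Omega$. The same holds at $Y$.

A *simple pair* is a unit vector $W_\sigma(u\otimes v)\Omega$ with a single label $a$. On two separated squares concentric with the holes, it restricts to a product state $\lambda_u\otimes\lambda_v$. Each factor depends only on the ray of its own internal vector. On a concentric annulus of width at least $r_0$ outside $X^{+r_0}$, the state $\lambda_u$ depends only on $a$, and different labels give orthogonal states.

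**(M6) Hopping.** Let $\sigma'$ arise by lengthening or shortening $\sigma$ along a path $\tau$ from $Y$ to $Y'$. For every label-preserving contraction $h$ there is a contraction $H_\tau(h)$ on $(Y\cup\tau\cup Y')^{+r_0}$, independent of the rest of $\sigma$, such that $H_\tau(h)W_\sigma(M)\Omega=W_{\sigma'}(Mh)\Omega$. The same holds at the source.

These properties restate the theorem that Levin–Wen models realize Turaev–Viro theory [10,11]. By that theorem, the clean space of a disc with holes is
$$\bigoplus_{c,\vec a}\mathcal H^c_{\rm out}\otimes\mathcal H^{a_1}_{X_1}\otimes\dots\otimes\mathcal H^{a_n}_{X_n}\otimes\operatorname{Hom}(c,a_1\otimes\dots\otimes a_n),$$
compatibly with gluing and braiding. The operators $W,\pi,H$ act by $M,A,h$ on the internal spaces, by a coevaluation or an identity on the last factor, and trivially on $\mathcal H_{\rm out}$. These are the Drinfeld insertions of [11]. Degrees of freedom inside a hole only enlarge its internal spaces.

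## 3. Reduction to an exact statement

Assume $\mathcal A\to\mathcal B$, and enlarge $r_0$ so that $r_0\ge r$. A *frame* is a finite circuit $V$ of depth at most $r_0$ on the unmeasured qudits. Put $\Omega_V=V\Omega_{\mathcal B}$ and let $\omega_V$ be its state. "In frame $V$" means that operators are conjugated by $V$, which enlarges supports by at most $r_0$.

**Lemma 3.** *For every $\Lambda=\Lambda_L$ there are a depth-$r$ circuit $U$ and finitely many probabilities $p_j$, outcome patterns $m_j$ on $\Lambda$ and frames $V_j$, such that $\psi=U\Omega_{\mathcal A}$ satisfies*
$$\langle\psi,(|m\rangle\langle m|\otimes O)\psi\rangle=\sum_{j:\,m_j=m}p_j\,\omega_{V_j}(O)$$
*for all $m$ and all $O$ on the unmeasured qudits of $\Lambda$.*

*Proof.* Apply the definition to a slightly larger square and let $\epsilon\to0$. The output is clean on $\Lambda^{+2r_0}$ with probability tending to one. By (M2) and gentle measurement, the conditional outputs approach $\omega_{\mathcal B}$ on $\Lambda^{+r_0}$ in mean. So the state on $\Lambda$ before correction approaches the convex hull of the compact set $\{|m\rangle\langle m|\otimes\omega_V|_\Lambda\}$. Pass to a subsequence on which the first circuit converges near $\Lambda$, and apply Carathéodory's theorem. ∎

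Abbreviate $\omega_j=\omega_{V_j}$ and $\Omega_j=\Omega_{V_j}$, and let $J$ have law $(p_j)$.

Any ensemble decomposition can be realized by measuring a purification. So, after adjoining an ancilla in a fixed state, there are mutually orthogonal projections $\Pi_j=|m_j\rangle\langle m_j|\otimes\Pi_j'$, with $\Pi'_j$ acting outside $\Lambda$, such that $\sum_j\Pi_j\psi=\psi$ and $\langle\psi,\Pi_jO\psi\rangle=p_j\omega_j(O)$.

For a family $(A_j)$ of operators on the unmeasured qudits of $\Lambda$, put $\widehat A=\sum_j\Pi_jA_j$. Then
$$\langle\widehat A\psi,\widehat{A'}\psi\rangle=\mathbb E\,\langle A_J\Omega_J,A'_J\Omega_J\rangle.\tag{1}$$

## 4. Bands are rigid

This section concerns the $\mathcal B$ model. It builds on the idea that local circuits permute anyon types [12]. Fix constants $r_0<r_1<r_2<r_3<s$, each 100 times the previous one. For two frames put
$$\delta_z=\|\omega_V-\omega_{V'}\|_{z^{+10r_0}},\qquad\delta_N^2=\sum_{z\in N}\delta_z^2.$$
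Here $\approx$ means equality up to an error that tends to zero with $\epsilon$, uniformly in the frames and in the lengths of the strings.

**Lemma 4.** *We have $\omega_{V'}(1-VQ_zV^*)\le\delta_z^2$. If $N$ is a disc and $X^{+2r_0}\subset N$, then $\|\omega_V-\omega_{V'}\|_X\le2\delta_N$.*

*Proof.* Let $h=1-VQ_zV^*$, $p=\omega_{V'}(h)$ and $P=V'P_{z^{+5r_0}}V'^*$. By (M2), $PhP=pP$, so $\|hP\|=\sqrt p$. Since $\omega_{V'}(hP)=p$ and $\omega_V(hP)=0$, we get $p\le\delta_z\sqrt p$. This is the first claim.

Hence $\Omega_{V'}$ fails the test $VP_NV^*$ with probability at most $\delta_N^2$. Gentle measurement and (M2) give the second claim. ∎

**Lemma 5.** *Let $\sigma$ be a string with endpoints at least $2s$ apart, let $N\supset\sigma^{+s}$ be a disc, and suppose $\delta_N\le\epsilon$. Let $W'$ create a simple pair along $\sigma$ in frame $V'$, with holes of radius $r_i$, $i\in\{0,1\}$. Then $W'\Omega_V\approx W\Omega_V$, where $W$ creates a simple pair along $\sigma$ in frame $V$, with holes of radius $r_{i+1}$. For small $\epsilon$, different labels of $W'$ give different labels of $W$.*

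*Proof.* By Lemma 4, the states of $\chi=W'\Omega_V$ and $\chi'=W'\Omega_{V'}$ agree on $\sigma^{+2r_3}$ up to $2\epsilon$.

For $z\notin\sigma^{+r_3}$, the projector $VQ_zV^*$ commutes with $W'$ and fixes $\chi$. For $z\in\sigma^{+r_3}$ outside the larger holes, (M2) shows that $\chi'$ agrees with $\omega_{V'}$ on $z^{+2r_0}$. By Lemma 4, $\chi'$ violates one of these projectors with probability at most $\epsilon^2$. So $\chi$ does with probability at most $\epsilon^2+2\epsilon$.

By (M3), $\chi$ is therefore close to a two-hole vector in frame $V$. Write its Schmidt decomposition as $\sum_l\sqrt{q_l}\,\chi_l$, where the $\chi_l$ are simple pairs with orthonormal internal vectors $u_l,v_l$. The projection
$$\sum_l\pi_X(|u_l\rangle\langle u_l|)\,\pi_Y(|v_l\rangle\langle v_l|)$$
has expectation $1$ in this vector, and expectation $\sum_lq_l^2$ in the product of its two marginals. By (M5), $\chi'$ is a product on the two squares of radius $r_3$. Hence $\sum_lq_l^2\approx1$, and one simple pair dominates.

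Finally, different labels of $W'$ give nearly orthogonal states on the annulus between radii $r_3/4$ and $3r_3/4$ about the source. Equal labels of $W$ give equal states there. ∎

Let $\gamma$ be a simple axis-parallel path from $x$ to $y$ that starts and ends heading east, with all features much larger than $s$. Its *band* consists of two parallel strands $\gamma^\uparrow,\gamma^\downarrow$, at distance $s$ on either side. The upper strand is oriented along $\gamma$ and the lower one against it. They end in holes of radius $r_1$ at $x\pm(0,s)$ and $y\pm(0,s)$. Join the two holes at $x$, from source to target, by a U-shaped string $\kappa_x$ reaching a distance $s$ into the band. Define $\kappa_y$ likewise.

A *socket* at $x$ is a choice of a unit internal vector, for each label $b$, in each of the two holes at $x$. Fix a frame $V$ and sockets at both ends. They determine operators $W^b_\uparrow,W^b_\downarrow,K_x^b,K^b_y$ that create simple pairs along $\gamma^\uparrow,\gamma^\downarrow,\kappa_x,\kappa_y$.

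These four strings close up to an unknot. Its framing is zero, because the straightened picture is mirror symmetric. So (M4) gives
$$\langle K^b_xK^b_y\Omega_V,\ W^b_\uparrow W^b_\downarrow\Omega_V\rangle=1/d_b.\tag{2}$$
With $\Delta=\sum_bd_b^2$, define the *band operator*
$$\mathbf W_\gamma=\Delta^{-1/2}\sum_bd_b\,W^b_\uparrow W^b_\downarrow .$$
Its norm is bounded independently of $\gamma$, and $\mathbf W_\gamma\Omega_V$ is a unit vector.

**Lemma 6.** *Let $V,V'$ be frames with sockets, and suppose $\delta_N\le\epsilon$ for $N=\gamma^{+20s}$. Suppose there are permutations $f_x,f_y$ of the labels with $\|(K'^a_e-K_e^{f_e(a)})\Omega_V\|\le\epsilon$ for all $a$ and $e\in\{x,y\}$. Then $\mathbf W'_\gamma\Omega_V\approx\mathbf W_\gamma\Omega_V$.*

*Proof.* Put $\chi=W'^a_\uparrow\Omega_V$ and $\chi_e=W_\uparrow^{f_e(a)}\Omega_V$. Consider the square of radius $r_3$ about the upper hole at $e$. There the states of
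$$\chi,\quad W'^a_\uparrow\Omega_{V'},\quad K'^a_e\Omega_{V'},\quad K'^a_e\Omega_V,\quad K_e^{f_e(a)}\Omega_V,\quad\chi_e$$
successively agree up to $O(\epsilon)$, by Lemma 4, (M5) and the hypothesis.

By Lemma 5, each of $\chi,\chi_x,\chi_y$ is close to a simple pair in frame $V$ with holes of radius $r_2$. For the last two, apply the lemma with equal frames. By (M5), simple pairs with nearly equal states around a hole have the same label and nearly the same internal ray there.

So all three labels coincide, and the last claim of Lemma 5 gives $f_x(a)=f_y(a)=:b$. Both internal rays now match, so $W'^a_\uparrow\Omega_V$ is close to $W^b_\uparrow\Omega_V$ up to a phase. The same holds for the lower strand. Since the strands have disjoint supports,
$$W'^a_\uparrow W'^a_\downarrow\Omega_V\approx e^{i\theta}W^b_\uparrow W^b_\downarrow\Omega_V,\qquad K'^a_xK'^a_y\Omega_V\approx K^b_xK^b_y\Omega_V .$$
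Take inner products, and use Lemma 4 and (2) in both frames. This gives $1/d_a\approx e^{i\theta}/d_b$. Hence $d_a=d_b$ for small $\epsilon$, and $e^{i\theta}\approx1$. Now sum over $a$. ∎

A single string would be determined only up to a phase. That ambiguity is what allows Abelian gauging.

## 5. Estimating the frame

Here we use a multiscale form of the "pinning" argument of [13].

**Probes.** Give the sites independent uniform marks. Let $\mathcal P$ consist of the sites whose mark is the smallest within distance $50r_0$. For $z\in\mathcal P$ with $z^{+10r_0}\subset\Lambda$, let $\xi_z$ be the outcome of a fixed informationally complete measurement on $z^{+10r_0}$ in the state $\omega_J$. For other $z$, let $\xi_z$ be constant. Property (M2) gives:

$(*)$ In any state that is clean on $z^{+12r_0}$ in frame $V_j$, the probe at $z$ has the same law as in $\omega_j$. It is also uncorrelated with everything outside $z^{+14r_0}$.

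In particular, the $\xi_z$ are independent given $(J,\mathcal P)$.

**Figures.** We draw figures in $\mathbb R^2$ with rational vertices and place them on the lattice by $p\mapsto w+\lfloor tp\rfloor$. Here $w$ is uniform in $\Lambda_{L/4}$ and the scale $t$ is chosen below. Neighbourhoods $X^{+r}$ remain in lattice units.

An *obstacle* $S$ is a closed axis-parallel rectangle or half-plane. Let $\Gamma$ be a finite union of points and axis-parallel segments disjoint from $S$. Put $N=\Gamma^{+20s}$ and $N'=\Gamma^{+30s}$. Given an integer $n$, let the data $\Theta$ consist of:

- the set $\mathcal P$;
- the outcomes $m_J$ in $\Lambda\setminus S^{+n}$;
- the probes $\xi_z$ with $z\notin N'$ and $z^{+10r_0}\subset\Lambda\setminus S^{+n}$.

Let $J^*$ be a fresh sample from the conditional law of $J$ given $\Theta$.

**Lemma 7.** *There are integers $n=n_L\in[L^{1/4},L^{1/2}]$ such that, with $t=n\sqrt{\log L}$, every fixed pair $(S,\Gamma)$ satisfies*
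$$\mathbb E\min\big(1,\delta_N(V_J,V_{J^*})^2\big)=O\big((\log L)^{-1/2}\big).$$

*Proof.* All informations are conditioned on $\mathcal P$. Since $m_J$ is a function of $J$, the probe $\xi_z$ is independent of all other outcomes given $J$. So if $C$ is any collection of other outcomes,
$$I(J;\xi_z\mid C)=H(\xi_z\mid C)-H(\xi_z\mid J),$$
and this decreases when $C$ is enlarged.

Fix a total order on the sites. For a rectangle $R\subset\Lambda$, let $m_R$ be the restriction of $m_J$ and let $R^\circ=\{z:z^{+10r_0}\subset R\}$. Define
$$\iota_R(z)=I\big(J;\xi_z\mid m_R,\ (\xi_{z'})_{z'\in R^\circ,\ z'<z}\big).$$
Let $\rho_R$ be the state of $\psi$ on $R$, and let $\mathsf S$ be von Neumann entropy. Then
$$\sum_{z\in R^\circ}\iota_R(z)=I(J;\xi_{R^\circ}\mid m_R)\le\mathbb E\,\mathsf S(\rho_{R\mid m_R})\le\mathsf S(\rho_R)=O(L).\tag{3}$$
The steps are the chain rule, Holevo's bound, the fact that a projective measurement does not increase the mean entropy of the conditional state, and (M1). The circuit $U$ preserves (M1).

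Let $R_1(z,n),\dots,R_4(z,n)$ be the rectangles obtained by cutting $\Lambda$ along an axis-parallel line at distance $n$ from $z$ and keeping the side containing $z$. Let $g(n)$ be the average of $\sum_i\iota_{R_i(z,n)}(z)$ over $z\in\Lambda_{L/2}$.

Only $O(L)$ rectangles occur, so (3) gives $\sum_{L^{1/4}\le n\le L^{1/2}}g(n)=O(1)$. Comparison with the harmonic series yields an $n$ in this range with
$$n\,g(n)=O(1/\log L).$$

Since $t/n\to\infty$, for large $L$ every $z\in N'$ has a rectangle $R_i(z,n)$ disjoint from $S^{+n}$. By the chain rule and the monotonicity above,
$$I:=I(J;\xi_{N'}\mid\Theta)\le\sum_{z\in N'}\sum_i\iota_{R_i(z,n)}(z).$$
We have $|N'|=O(t)$ and $t=o(L)$. So the average of $I$ over $w$ is $O(tg(n))=O((\log L)^{-1/2})$.

Given $\Theta$ and $J=j$, the law $q_j$ of $\xi_{N'}$ is a product. Squared Hellinger distance is at most relative entropy, so the triangle inequality gives $\mathbb E\operatorname{Hel}^2(q_J,q_{J^*})\le4I$. Hellinger affinity is multiplicative and the probes are informationally complete. Hence, for a constant $c>0$,
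$$\operatorname{Hel}^2(q_J,q_{J^*})\ge c\min\Big(1,\sum_{z\in\mathcal P\cap N}\delta_z^2\Big).$$

The pair $(J,J^*)$ depends on $\mathcal P$ only through $\mathcal P\setminus N'$, which is independent of $\mathcal P\cap N$. Each site lies in $\mathcal P$ with a fixed positive probability. Finally, $\min(1,x)\ge(x/y)\min(1,y)$ for $0\le x\le y$. Apply this with $y=\delta_N^2$ and average over $\mathcal P\cap N$. ∎

**From estimates to operators.** Let $(A_j)$ be a family supported in $N$. For fixed $\mathcal P$, let $E_\Theta$ be the POVM element of the data. Define
$$Z=\mathbb E_{\mathcal P}\sum_\Theta E_\Theta\otimes\mathbb E[A_{J^*}\mid\Theta].$$
This operator is supported in $\Lambda\setminus S^{+n}$, and $\|Z\|\le\max_j\|A_j\|$. Let $(O_j)$ be a family such that $O_j\Omega_j$ is clean in frame $V_j$ around every probe used in $\Theta$. Then
$$\|(Z-\widehat A)\widehat O\psi\|^2\le\mathbb E\,\|(A_{J^*}-A_J)O_J\Omega_J\|^2.\tag{4}$$
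Indeed, $Z$ commutes with each $\Pi_j$. On the range of $\Pi_j$, the Kadison–Schwarz inequality gives
$$|Z-A_j|^2\le\mathbb E_{\mathcal P}\sum_\Theta E_\Theta\otimes\mathbb E\big[\,|A_{J^*}-A_j|^2\ \big|\ \Theta\big].$$
Evaluating this with (1) and $(*)$ proves (4).

**Choosing sockets.** Put $\eta=(\log L)^{-1/8}$. For each point $x$, partition the density matrices on $x^{+10s}$ by a randomly shifted cubic grid of mesh $\eta$. In each cell containing some $\omega_V$, fix one such reference frame. In that frame fix simple-pair operators along $\kappa_x$, one for each label, with holes of radius $r_0$.

Suppose $\omega_j$ lies in this cell. By Lemma 5 with $\epsilon=O(\eta)$, the frame $V_j$ has a socket whose operators $K^b_x$ approximate the reference operators on $\Omega_j$, after a permutation of labels. Choose such a socket. Do this separately for $x$ as the start and as the end of a band.

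If $x\in\Gamma$, Lemmas 4 and 7 show that $\omega_J$ and $\omega_{J^*}$ differ on $x^{+10s}$ by $O(\eta^2)$ in mean. So they lie in the same cell with probability tending to one. In that case their sockets match as Lemma 6 requires. Thus every path $\gamma\subset\Gamma$ that carries a band satisfies
$$\mathbb E\,\|(\mathbf W_{\gamma,J^*}-\mathbf W_{\gamma,J})\Omega_J\|^2\to0\qquad(L\to\infty).\tag{5}$$

There are only countably many figures. We can therefore fix $w$ and the grids, for each $L$, so that the expectations in Lemma 7 and (5) still tend to zero for every figure. From now on, $\approx$ means that the difference tends to zero as $L\to\infty$.

## 6. Bands are anyon pairs of the input

An *arc* is a simple axis-parallel path that never moves west, and that starts and ends heading east. Arcs with the same endpoints are isotopic. For a system $\mathbf D$ of disjoint arcs, define the unit vector
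$$\chi_{\mathbf D}=\prod_{\gamma\in\mathbf D}\widehat{\mathbf W}_\gamma\,\psi.$$
A *move* either adds an arc, or lengthens or shortens an arc at one end. Its *track* is the path added or removed.

**Lemma 8.** *Let $\beta$ be a move whose track avoids the obstacle $S$. Take finitely many systems $\mathbf D$ to which it applies. There is an operator $Z$ on $\Lambda\setminus S^{+n}$, of bounded norm, with $Z\chi_{\mathbf D}\approx\chi_{\beta\mathbf D}$ for all of them. If $\beta$ lengthens or shortens an arc, then $\|Z\|\le1$.*

*Proof.* Let $\Gamma$ contain the track and all endpoints lying outside $S$. No probe in $\Theta$ is then near a hole. So (4) applies with $O_j=\prod_{\gamma\in\mathbf D}\mathbf W_{\gamma,j}$.

Suppose $\beta$ adds $\gamma$, and take $A_j=\mathbf W_{\gamma,j}$. Then $O_J$ is bounded and commutes with $A_{J^*}-A_J$, so (5) proves the claim.

Otherwise, let $A_j$ be the product of the hopping operators (M6) for the two strands, in frame $V_j$, sending socket vectors to socket vectors. Truncate the affected arc a short distance from the track. Call the truncated arc $\gamma_1$ before the move and $\gamma_2$ after it. Both avoid $S$, and we add them to $\Gamma$. By (5) and Lemma 4, in mean square,
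$$A_{J^*}\mathbf W_{\gamma_1,J}\Omega_J\approx A_{J^*}\mathbf W_{\gamma_1,J^*}\Omega_J\approx\mathbf W_{\gamma_2,J^*}\Omega_J\approx\mathbf W_{\gamma_2,J}\Omega_J=A_J\mathbf W_{\gamma_1,J}\Omega_J .$$
The middle step holds because it is an exact identity on $\Omega_{J^*}$.

The vector $O_J\Omega_J$ is obtained from $\mathbf W_{\gamma_1,J}\Omega_J$ by hopping the other end and adding the other bands. These bounded operators commute with $A_{J^*}-A_J$. So the right side of (4) tends to zero. ∎

Now give the $\mathcal A$ model holes of radius $1$ in figure units. Write $T_\gamma(M)=UW_\gamma(M)U^*$ for its pair operators.

**Lemma 9.** *Let $\gamma$ be an arc from $x$ to $y$ with vertices in $10\mathbb Z^2$. Then $\chi_\gamma\approx T_\gamma(M_{xy})\psi$ for some $M_{xy}$ depending only on $x$, $y$ and $L$.*

*Proof.* Cover the complement of the two holes by finitely many obstacles: four half-planes that avoid $\gamma$, and rectangles that avoid $x$ and $y$. For each such $S$, deform $\gamma$ to a path $\gamma_S$ avoiding $S$, keeping short end segments fixed. By (M4), $\widehat{\mathbf W}_{\gamma_S}\psi=\chi_\gamma$.

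By (4) and (5), $\chi_\gamma\approx Z_S\psi$ with $Z_S$ supported in $\Lambda\setminus S^{+n}$. The vector $Z_S\psi$ lies in the vacuum Hilbert space of the $\mathcal A$ model and is clean on $S$ in frame $U$. The finitely many projections onto these clean subspaces commute. So $\chi_\gamma$ is close to a vector that is clean outside the two holes, and (M3) applies. Independence of the arc follows from (M4) in both models. ∎

Fix finitely many systems with vertices in $100\mathbb Z^2$. Choose points $x_0,y_0\in100\mathbb Z^2$ far to their west and east respectively, and put $M=M_{x_0y_0}$. Matrices are compared in Hilbert–Schmidt norm.

**Lemma 10.** *There are label-preserving contractions $h_x,k_y$ with $h_x^*h_xM\approx M\approx Mk_yk_y^*$, such that each of the fixed systems satisfies*
$$\chi_{\mathbf D}\approx\prod_{(\gamma:\,x\to y)\in\mathbf D}T_\gamma(h_xMk_y)\,\psi.\tag{6}$$

*Proof.* Shorten an arc from $x_0$ to $y_0$ so that it ends at $y$. By Lemma 8, this is implemented by a contraction $Z$ supported away from the hole at $x_0$. Both vectors are normalized, so $Z^*Z$ nearly fixes the first. Hence their states near that hole nearly agree.

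By (M5), $M_{x_0y}M^*_{x_0y}\approx MM^*$ in trace norm. The Powers–Størmer inequality and polar decomposition give a contraction $k_y$ with $M_{x_0y}\approx Mk_y$. Comparing norms gives $Mk_yk_y^*\approx M$. Define $h_x$ in the same way by $M_{xy_0}\approx h_xM$, and take $h_{x_0}=k_{y_0}=1$.

Call a system *good* if (6) holds. The empty system is good. So is any single arc that starts at $x_0$ or ends at $y_0$. We extend this by the following rule.

> Let $\alpha,\beta$ be commuting moves. Suppose an obstacle $S$ contains all points within $2$ figure units of the track of $\alpha$, and avoids the track of $\beta$. If $\mathbf D$, $\alpha\mathbf D$ and $\beta\mathbf D$ are good, then so is $\alpha\beta\mathbf D$.

To prove the rule, note that on the right side of (6) the move $\alpha$ is implemented, up to $\approx$, by a bounded operator $T$ supported in $S$. It is either a pair operator, or a hopping operator with matrix $k_y^*k_{y'}$ or $h_{x'}h_x^*$. Take $Z$ from Lemma 8 for $\beta$. It commutes with $T$, so
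$$\chi_{\alpha\beta\mathbf D}\approx Z\chi_{\alpha\mathbf D}\approx ZT\chi_{\mathbf D}=TZ\chi_{\mathbf D}\approx T\chi_{\beta\mathbf D}.$$
This proves the rule.

Take a single arc from $x$ to $y$ with vertices in $10\mathbb Z^2$, and extend it to an arc from $x_0$ to $y_0$. Apply the rule to the two shortening moves, with $S$ the half-plane west of $x+(2,0)$. This shows that the arc is good.

For several arcs, cut each arc at distance $10$ before and after each vertical segment. The bounding box of a piece, enlarged by $2$, avoids the other arcs. Now induct on the total number of pieces. Let $\alpha$ add the last piece of one arc, and let $\beta$ add the whole of another arc. The three smaller systems are good by induction, so the rule applies. ∎

## 7. Equality of link invariants

Every framed oriented link arises, as in (M4), from two systems of arcs $\mathbf D,\mathbf D'$. To see this, take a diagram and deform each crossing so that the lower strand moves east and the upper strand moves west. Cut the diagram at the extrema of the horizontal coordinate. The eastward pieces form $\mathbf D$, and the reversed westward pieces form $\mathbf D'$.

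Inserting a small zigzag adds one arc to each system. Viewed along the north–south axis, which is the framing direction, the zigzag is a curl of either chosen sign. So every framing occurs. Finally, approximate by axis-parallel paths and rescale.

Fix finitely many such presentations. In a given one, let component $i$ contain $q_i$ arcs of $\mathbf D$, and put $q=\sum_iq_i$. We compute $\langle\chi_{\mathbf D'},\chi_{\mathbf D}\rangle$ in two ways.

In the $\mathcal B$ model, the bands double each component. The sockets force a common label $b$ along it, so the component is coloured by $b\otimes\bar b$ and $b$ is summed over. Each of the $2q$ bands contributes a factor $\Delta^{-1/2}$. By (1) and (M4), the overlap is $\Delta^{-q}\langle\mathsf L\rangle_B$.

In the $\mathcal A$ model, use Lemma 10 and (M4). The contractions cancel in the traces. With $\rho_a=M^aM^{a*}\ge0$, we obtain
$$\Delta^{-q}\langle\mathsf L\rangle_B\approx\sum_{\vec a}\langle\mathsf L\rangle_{\vec a}\prod_i\operatorname{Tr}\rho_{a_i}^{\,q_i}.\tag{7}$$

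Include among the presentations the zero-framed unknot with $q=1,3,5$, obtained by inserting pairs of opposite zigzags. Then $\sum_ad_a\operatorname{Tr}\rho_a^q\approx\Delta^{1-q}$ for these $q$. Hence
$$\sum_ad_a\operatorname{Tr}\big[\rho_a(\rho_a^2-\Delta^{-2})^2\big]\approx0.$$
So the eigenvalues of $\rho_a$ exceeding $1/(2\Delta)$ tend to $1/\Delta$, and the others have sum tending to zero. The number $n_a$ of the former is bounded, so it is constant along a subsequence. Along that subsequence, $\operatorname{Tr}\rho_a^q\to n_a\Delta^{-q}$ for every $q\ge1$.

Put $F=\bigoplus_an_a\,a$. It has dimension $\Delta$, and (7) gives $\langle\mathsf L\rangle_F=\langle\mathsf L\rangle_B$ for all the chosen links. Up to isomorphism, $\mathcal A$ has finitely many objects of dimension $\Delta$. So one $F$ works for all links. This proves the first assertion of Theorem 1.

## 8. Categorical consequences

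The next lemma uses the modularization theory of Müger and Bruguières [14].

**Lemma 11.** *Let $\mathcal C,\mathcal D$ be unitary braided fusion categories generated by objects $X,Y$ with equal link invariants. Then $\overline{\mathcal C}\simeq\overline{\mathcal D}$.*

*Proof.* The objects $X$ and $Y$ define ribbon $*$-functors from the linear category of framed oriented tangles. These functors have the same kernel, because the trace of $f^*f$ is a linear combination of link invariants. Divide by the kernel and complete under direct sums and summands. This gives a semisimple unitary ribbon category $\mathcal T$, possibly with infinitely many simple objects. It has dominant ribbon functors to $\overline{\mathcal C}$ and $\overline{\mathcal D}$, meaning that every object of the target is a summand of an image.

Let $\Phi$ be either functor, and let $\mathcal E$ be the Müger centre of $\mathcal T$. We show that the target of $\Phi$ is determined by $\mathcal T$.

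Suppose $E$ is simple and $1\subset\Phi(E)$. For simple $T$, the partial trace over $T$ of the double braiding is a scalar on $E$. Restricting to $1\subset\Phi(E)$ shows that this scalar is $d_T$. So the unitary double braiding has trace $d_Ed_T$ and is the identity. Thus $E\in\mathcal E$.

It follows that the commutative ind-algebra
$$R=\bigoplus_{E\in\operatorname{Irr}\mathcal T}E\otimes\operatorname{Hom}(\Phi E,1)$$
is supported on $\mathcal E$ and depends only on $\Phi|_{\mathcal E}$. The adjunction $\operatorname{Hom}(\Phi T,\Phi T')=\operatorname{Hom}(T,R\otimes T')$ and dominance identify the target of $\Phi$, as a braided category, with the idempotent completion of the category of free $R$-modules.

By dominance, $\Phi(\mathcal E)$ lies in the Müger centre of the target, which is $\mathrm{Vec}$ or $\mathrm{sVec}$. So $\Phi|_{\mathcal E}$ is a symmetric tensor functor to $\mathrm{sVec}$. Any two such functors are monoidally isomorphic [15]. Hence the two algebras $R$ are isomorphic. ∎

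Since $B$ generates $\mathcal B_{\rm ad}$, **Theorem 1 follows**, with $\mathcal D$ the subcategory generated by $F$. ∎

To iterate it, write $\mathcal C\le\mathcal A$ if $\mathcal C$ arises from $\mathcal A$ by finitely many passages to fusion subcategories or to targets of dominant ribbon functors, all categories being unitary. Each such step lowers the Frobenius–Perron dimension unless it is an equivalence.

The operation $\flat$ is monotone for $\le$, for the following reasons.

- By Lemma 11, a dominant ribbon functor does not change $\overline{\mathcal C}$.
- Hence $\mathcal C\subset\mathcal I$ implies $\overline{\mathcal C}\le\overline{\mathcal I}$, by passing to the image of $\mathcal C$ in $\overline{\mathcal I}$. Applied to adjoint subcategories, this handles inclusions.
- If there is a dominant functor from $\mathcal A$ to $\mathcal C$, then $\mathcal C_{\rm ad}$ lies in the image $\mathcal I$ of $\mathcal A_{\rm ad}$. So $\mathcal C^\flat\le\overline{\mathcal I}\simeq\mathcal A^\flat$.

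Write $\mathcal B^{\flat k}$ for the $k$-th iterate. Theorem 1 and induction give
$$\mathcal B\text{ reachable from }\mathcal A\text{ in }k\text{ shots}\quad\Longrightarrow\quad\mathcal B^{\flat k}\le\mathcal A.\tag{8}$$

### Proof of Theorem 2

We use three known facts.

- Solvability is preserved by subcategories, dominant images, and extensions and equivariantizations by Abelian groups. Also $\operatorname{Rep}G$ is solvable exactly when $G$ is [16].
- For modular $\mathcal B$, the subcategory $\mathcal B_{\rm ad}$ and the subcategory $\mathcal B_{\rm pt}$ of Abelian anyons are each other's centralizers. Moreover $\mathcal B$ is an extension of $\mathcal B_{\rm ad}$ by an Abelian group [17].
- Condensation preserves the Witt class, and Drinfeld centres are Witt trivial. A Witt-trivial pointed modular category without nontrivial bosons is $\mathrm{Vec}$ [18].

**(a)** Suppose $\mathcal A\to\mathcal B$ with $\mathcal A$ solvable. Then $\mathcal B^\flat$ is solvable by Theorem 1. The Müger centre of $\mathcal B_{\rm ad}$ lies in $\mathcal B_{\rm pt}$, so $\mathcal B_{\rm ad}$ is an equivariantization of $\mathcal B^\flat$ by an Abelian group. Therefore $\mathcal B$ is solvable, and induction gives necessity. Sufficiency is [5].

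Doubled Fibonacci is not solvable, because its dimension is not an integer. If $G$ is not solvable, neither is $D(G)\supset\operatorname{Rep}G$.

**(c)** Put $G^\flat=[G,G]Z(G)/Z(G)$, where $Z(G)$ is the centre. The objects of $D(G)$ are $G$-graded spaces with a compatible $G$-action. Those centralizing all Abelian anyons are the ones graded by $[G,G]$ on which $Z(G)$ acts trivially.

Regrade along $[G,G]\to G^\flat$, and restrict the action of $G/Z(G)$ to $G^\flat$. This is a ribbon functor from $D(G)_{\rm ad}$ to $D(G^\flat)$. It is dominant: the object $\mathbb C[[G,G]]\otimes\mathbb C[G/Z(G)]$ maps to one with full support and free $G^\flat$-action, which contains every simple object. Hence
$$D(G)^\flat\simeq D(G^\flat).$$

By (8), $k$ shots suffice only if $k$ iterations of $\flat$ trivialize $G$. One iteration lowers the Fitting length by at most one. Indeed, if $G^\flat=1$ then $G$ is nilpotent. Otherwise $[G,G]Z(G)$ is a central extension of $G^\flat$, so it has the same Fitting length, and its quotient in $G$ is Abelian. This gives the lower bound.

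An iterated wreath product of $k$ cyclic groups of distinct prime orders has Fitting length and derived length both equal to $k$. By [3], it needs exactly $k$ shots.

**(b)** If $\mathrm{Vec}\to\mathcal B$, then $\mathcal B^\flat=\mathrm{Vec}$, so $\mathcal B_{\rm ad}$ is Tannakian. Let $\mathcal E\supset\mathcal B_{\rm ad}$ be a maximal Tannakian subcategory. Its centralizer satisfies $\mathcal E\subset\mathcal E'\subset\mathcal B_{\rm pt}$. Thus $\overline{\mathcal E'}$ is pointed, modular and Witt trivial. By maximality it has no nontrivial bosons, so it is $\mathrm{Vec}$. Hence $\mathcal E=\mathcal E'$ is a Lagrangian subgroup. The converse is [2].

For $D(G)$, one shot forces $G^\flat=1$, which means nilpotency class at most two. The converse is [3]. The group $S_3$ is not nilpotent, and the adjoint subcategory of doubled Ising contains a fermion. So neither theory can be prepared in one shot. Two shots suffice for both [3,5].

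**(d)** If $\mathcal B_{\rm pt}$ is trivial, then $\mathcal B^\flat=\mathcal B$. For two such theories, mutual reachability and (8) give $\mathcal A\le\mathcal B\le\mathcal A$. Their dimensions agree, so $\mathcal A\simeq\mathcal B$. ∎

## References

1. S. Bachmann, M. Rahnama, G. Tournaire, *Local measurements and the entanglement transition in quantum spin chains*, arXiv preprint, February 2026.
2. N. Tantivasadakarn, R. Verresen, A. Vishwanath, *Shortest route to non-Abelian topological order on a quantum processor*, arXiv:2209.03964.
3. N. Tantivasadakarn, A. Vishwanath, R. Verresen, *Hierarchy of topological order from finite-depth unitaries, measurement and feedforward*, PRX Quantum 4, 020339 (2023).
4. N. Tantivasadakarn, R. Thorngren, A. Vishwanath, R. Verresen, arXiv:2112.01519; S. Bravyi, I. Kim, A. Kliesch, R. Koenig, arXiv:2205.01933.
5. Y. Ren, N. Tantivasadakarn, D. J. Williamson, *Efficient preparation of solvable anyons with adaptive quantum circuits*, arXiv:2411.04985.
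6. T.-C. Lu, L. A. Lessa, I. H. Kim, T. H. Hsieh, PRX Quantum 3, 040337 (2022).
7. S. Bravyi, M. B. Hastings, F. Verstraete, Phys. Rev. Lett. 97, 050401 (2006).
8. Y. Ogata, *A note on invariants of mixed-state topological order in 2D*, arXiv:2601.09909.
9. Y. Zhang, I. H. Kim, Y. Bao, S. Vijay, arXiv:2605.15150; Z. Li, arXiv:2603.25023.
10. R. Koenig, G. Kuperberg, B. Reichardt, Ann. Phys. 325 (2010); A. Kirillov Jr., *String-net model of Turaev–Viro invariants*, arXiv:1106.6033.
11. A. Bols, B. Kjær, *Sector theory of Levin–Wen models I, II*, arXiv:2511.21521 and arXiv:2603.01936.
12. M. Beverland et al., *Protected gates for topological quantum field theories*, J. Math. Phys. 57 (2016).
13. P. Raghavendra, N. Tan, *Approximating CSPs with global cardinality constraints using SDP hierarchies*, SODA 2012; F. Brandão, A. Harrow, Commun. Math. Phys. 342 (2016).
14. M. Müger, Adv. Math. 150 (2000); A. Bruguières, Math. Ann. 316 (2000).
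15. S. Doplicher, J. E. Roberts, Invent. Math. 98 (1989); P. Deligne, *Catégories tensorielles*, Mosc. Math. J. 2 (2002).
16. P. Etingof, D. Nikshych, V. Ostrik, *Weakly group-theoretical and solvable fusion categories*, Adv. Math. 226 (2011).
17. S. Gelaki, D. Nikshych, *Nilpotent fusion categories*, Adv. Math. 217 (2008).
18. A. Davydov, M. Müger, D. Nikshych, V. Ostrik, *The Witt group of non-degenerate braided fusion categories*, J. Reine Angew. Math. 677 (2013).
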